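\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\OO{\mathcal{O}}
\newcommand\MM{\mathcal{M}}
\newcommand\BB{\mathcal{B}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fc{\mathfrak{c}}
\newcommand\xx{\mathbf{x}}
\newcommand\bs{\mathbf{s}}
\newcommand\bt{\mathbf{t}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\lz{\preccurlyeq}
\DeclareMathOperator\Nm{N}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\adj{adj}
\DeclareMathOperator\tr{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Deformations of the chordal cubic fourfold]
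{Manin's conjecture for deformations of the\\ chordal cubic fourfold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish Manin's conjecture, with a power saving, for the cubic fourfolds
$ax_1x_2x_3+by_1y_2y_3=c(x_1y_1^2+x_2y_2^2+x_3y_3^2)$ whenever $a(ab^2-4c^3)$ is not a square. These deformations of the chordal cubic are singular only along three conics, and their class group over $\QQ$ is $\ZZ$. The leading constant is a sum of two Euler products. We distribute the points over a sparse family of flag varieties and control this family by an amplified second moment.
\end{abstract}

\subjclass[2020]{11D25 (11D45, 11H06, 14G05)}
\maketitle
\tableofcontents

\section{Introduction}

Manin's conjecture \cite{FMT,BM,Peyre} describes how many rational points of bounded height a Fano variety should have. Among cubic hypersurfaces, fourfolds occupy a critical position. The expected number of zeros of a senary cubic form in a box is the square root of the number of integer points in the box, so the circle method meets its square-root barrier. For smooth cubic fourfolds there are only conditional asymptotic formulas \cite{Wang}. The unconditional results that we know of concern toric cubics \cite{BT} and three cubics with a singular surface: the cubic $x_1y_2y_3+x_2y_1y_3+x_3y_1y_2=0$ of Blomer, Br\"udern and Salberger \cite{BBS}, the chordal cubic, which Derenthal \cite{Der} treated using work of Schmidt \cite{Schmidt}, and the cubic $x_1y_1^2+x_2y_2^2+x_3y_3^2=0$ of Browning, Munshi and Wang \cite{BMW}. In these three cases the main term exceeds the barrier by at least one logarithm.

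We study the cubic fourfolds $X\subset\PP^5_\QQ$ defined by
\begin{equation}\label{eq:F}
F=ax_1x_2x_3+by_1y_2y_3-c(x_1y_1^2+x_2y_2^2+x_3y_3^2),
\end{equation}
where $a,b,c\in\ZZ$. Put
\[
\delta=a(ab^2-4c^3).
\]
The chordal cubic is the member $(a,b,c)=(4,1,1)$, for which $\delta=0$. Browning, Munshi and Wang single out the members with $\delta\neq0$ as possibly ``especially deep'', since they seem to have little linear structure \cite[Example~1.3(4)]{BMW}. They suggest that their method might extend to the case where $\delta$ is a nonzero square, in which a logarithm is again expected. We do not treat that case. We settle the generic case, in which there is no logarithm to spare: \emph{from now on, $\delta$ is not a square.} In particular, $ac\ne0$.

Let $H(\xx)=\max_i\{|x_i|,|y_i|\}^3$ be the anticanonical height of a point with coprime integral coordinates. The plane $x_1=y_2=y_3=0$ lies on $X$ and already has $\gg B$ points of height at most $B$. We therefore count on the open subset $U\subset X$ where $x_1x_2x_3\neq0$.

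\begin{theorem}\label{thm:main}
There is an absolute constant $\eta_0>0$ such that, whenever $\delta$ is not a square,
\[
\#\{\xx\in U(\QQ): H(\xx)\le B\}=c_XB+O(B^{1-\eta_0})
\]
with a constant $c_X>0$.
\end{theorem}

This is the predicted order of growth (Lemma~\ref{lem:geometry}). For instance, the theorem applies if the coefficient $b=1$ of the chordal cubic is replaced by any integer $b\neq\pm1$.

To describe the constant and the distribution of the points, fix a product of intervals $\BB\subset[-1,1]^6$ and a residue class $\xx_0+Q\ZZ^6$. Let $n_1=\partial F/\partial x_1=ax_2x_3-cy_1^2$. For each place $v$ of $\QQ$, the cone $F=0$ carries the Leray measure $\omega_v=|n_1|_v^{-1}\dd x_2\dd x_3\dd y_1\dd y_2\dd y_3$. With $\BB_\infty=\BB$, $\BB_p=\xx_0+Q\ZZ_p^6$ and the Hilbert symbol $(\cdot,\cdot)_v$, put
\[
\sigma_v^+=\int_{\BB_v}\omega_v,\qquad
\sigma_v^-=\int_{\BB_v}(n_1,\delta)_v\,\omega_v,\qquad
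\sigma^\pm=\sigma^\pm_\infty\prod_p\sigma_p^\pm .
\]
The products converge when the primes are taken in increasing order.

\begin{theorem}\label{thm:affine}
There is an absolute constant $\eta_1>0$ such that
\[
\#\{\xx\in B\BB\cap(\xx_0+Q\ZZ^6):F(\xx)=0,\ x_1x_2x_3\ne0\}
=(\sigma^++\sigma^-)B^3+O(B^{3-\eta_1}).
\]
In Theorem~\ref{thm:main}, $c_X=(\sigma^++\sigma^-)/(2\zeta(3))$, formed with $\BB=[-1,1]^6$ and $Q=1$.
\end{theorem}

The Hardy--Littlewood heuristic gives $\sigma^+$ alone. The second product comes from a Brauer class and cannot be omitted in general; see Remark~\ref{rem:brauer}.

Section~\ref{sec:geometry} describes the geometry of $X$. If $(x_2,x_3,y_1)$ is fixed, the zeros of $F$ lie in a few lattices of rank two. There are about $B^3$ such lattices, and each is expected to contain a bounded number of zeros. This yields the upper bounds of Section~\ref{sec:upper}, by the lattice method for conics used in \cite{HB}. It does not yield an asymptotic formula.

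In Section~\ref{sec:param}, we collect these lattices into about $B^2$ flag varieties, each with about $B$ points. They belong to a family of about $B^3$ flag varieties, over which one can take a second moment in the spirit of Rogers \cite{Rogers}. The second moment allows about $B^2$ exceptions, so it just fails.

Section~\ref{sec:flag} contains the main step. A congruence condition modulo a prime $p$ cuts each flag variety into about $p^2$ pieces, and the pieces are again members of the large family. For a single prime nothing is gained. However, different primes produce different members, and averaging over $p$ saves a power of $B$. This is related to Burgess's method \cite{Burgess} and to amplification by Hecke operators \cite{IS}, but no automorphic forms are needed.

In Section~\ref{sec:asymptotic}, we deduce that the number of zeros is close to the sum of the expected values for the lattices of rank two. Section~\ref{sec:expected} evaluates this sum.

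\subsection*{Notation}
Implied constants may depend on $a,b,c,Q$ and $\varepsilon$, and $B$ is large. We put $Z=B^\eta$, where the small absolute constant $\eta>0$ is chosen last. We write $A\lz A'$ if $A\ll Z^CA'$ with an absolute constant $C$ independent of $\eta$, and $A\approx A'$ if $A\lz A'\lz A$. Thus logarithms and divisor functions are $\lz1$. Several times we introduce a parameter, bound an error with exponents $C$ independent of it, and then fix it as a large power of $Z$. Only from then on is it absorbed into $\lz$. The \emph{powerful part} of an integer is the product of the prime powers $p^j$, $j\geq2$, dividing it exactly.

We use the following standard facts on a lattice with successive minima $\lambda_i$. The product of the $\lambda_i$ is comparable to the covolume, and there is a \emph{reduced} basis with lengths $\asymp\lambda_i$. There are $O(\sum_j T^j/(\lambda_1\cdots\lambda_j))$ nonzero vectors of length at most $T$; if we count directions, the term $j=1$ can be replaced by $1$. In rank two, the lattice points in a symmetric convex set are either collinear or $O(\mathrm{area}/\mathrm{covolume})$ in number. Also in rank two, the sum over a coset of a fixed compactly supported Lipschitz function, dilated by $T$, is its integral divided by the covolume, up to $O(1+T/\lambda_1)$.

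\section{Geometry}\label{sec:geometry}

For $\{i,j,k\}=\{1,2,3\}$, put
\[
z_i=(x_j,x_k,y_i),\qquad n_i=ax_jx_k-cy_i^2,\qquad \Delta_i=b^2y_i^2-4c^2x_jx_k .
\]
We omit the index when $i=1$ and write $w=(y_2,y_3)$. Then
\[
F=x_1n-q(w),\qquad q(w)=cx_2y_2^2-by_1y_2y_3+cx_3y_3^2 .
\]
The binary form $q$ has discriminant $\Delta$, and
\begin{equation}\label{eq:disc}
\delta y_1^2=a^2\Delta+4ac^2n .
\end{equation}
Let $K=\QQ(\sqrt\delta)$, with ring of integers $\OO$, norm $\Nm$ and quadratic character $\chi$. Let $\theta\in\OO$ be a root of $t^2-abt+ac^3$, which has discriminant $\delta$. The element $\xi=c^2y_1y_2-\theta x_3y_3$ satisfies
\begin{equation}\label{eq:norm}
\Nm\xi=c^2(ax_3q(w)-cy_2^2n)=c^2(n_1n_2-ax_3F).
\end{equation}

The next lemma shows that the conjecture of \cite{BM} predicts linear growth without a logarithm. It is not needed for the counting.

\begin{lemma}\label{lem:geometry}
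The singular locus of $X$ is the union of the three conics $x_i=y_j=y_k=n_i=0$. The singularities are terminal, and the class group of $X$ over $\QQ$ is generated by the hyperplane class.
\end{lemma}

\begin{proof}
Points with $x_1=x_2=x_3=0$ are smooth. On the chart $x_3=1$, with coordinates $n_1,n_2,y_1,y_2,y_3$, the equation is $c^2n_1n_2=\xi\bar\xi$. It is singular exactly where $n_1=n_2=y_3=y_1y_2=0$. Over $K$, the blow-up of $n_1=\xi=0$ has the two smooth charts $\{n_1=t\xi,\ c^2tn_2=\bar\xi\}$ and $\{\xi=tn_1,\ c^2n_2=t\bar\xi\}$, and its exceptional locus is a surface. So $X$ is Gorenstein and locally has a small resolution, hence is terminal.

The ring $\QQ[\xx]/(F)$ becomes factorial after inverting $n$. Its quotient by $n$ is the complete intersection $\QQ[\xx]/(n,q)$, all of whose components dominate the quadric cone $n(z)=0$. By \eqref{eq:disc}, $q$ is irreducible over the function field of this cone. Hence $n$ is a prime element, and $\QQ[\xx]/(F)$ is factorial by Nagata's criterion.
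\end{proof}

\section{Upper bounds}\label{sec:upper}

In this section, a \emph{zero} is a zero of $F$ in $\ZZ^6\cap[-B,B]^6$ with $x_1x_2x_3\ne0$. It is \emph{degenerate} if $\prod_iy_in_i\Delta_i=0$. Throughout the paper, a \emph{triple} is a point $z\in\ZZ^3\cap[-B,B]^3$ with $x_2x_3y_1n\Delta\ne0$. For a triple, let $g(z)$ be the largest integer $g$ with $g\mid n$ and $g^2\mid\Delta$, and put
\[
\Delta'=\Delta/g(z)^2,\qquad A(z)=1+B|\Delta'|^{-1/2}.
\]
Note that $g(z)\ll A(z)$. Let $N^*(z)$ be the number of nondegenerate zeros above $z$.

\begin{lemma}\label{lem:cover}
Let $z$ be a triple. The set of $w\in\ZZ^2$ with $n\mid q(w)$ is covered by at most $\tau(n^2)$ lattices of index at least $|n|/g(z)$. Every lattice contained in this set has index at least $|n|/g(z)$. For $T\ge1$, the set of $w\in[-B,B]^2$ with $|q(w)|\le T|n|$ is covered by $O(\log B)$ symmetric convex sets of area $O(T|n||\Delta|^{-1/2})$.
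\end{lemma}

\begin{proof}
Let $p^j\,\|\,n$. Over an extension of $\QQ_p$ of degree at most two, write $q=l_1l_2$ with integral linear forms. If $p^j\mid q(w)$, then $v_p(l_1(w))\ge i$ and $v_p(l_2(w))\ge j-i$ for one of the $2j+1$ numbers $i\in\frac12\ZZ\cap[0,j]$. Two vectors in the lattice so defined satisfy $v_p(\det(w,w'))+v_p(\Delta)/2\ge j$. This proves the first claim. If $n$ divides $q$ on a lattice of index $I$, then $n^2\mid I^2\Delta$, which gives the second. For the third, factor $q$ over $\CC$ into forms with coefficients $O(B^{1/2})$ and use the sets $|l_1|\le2^i$, $|l_2|\le2^{1-i}T|n|$ with $i\ll\log B$.
\end{proof}

\begin{prop}\label{prop:upper}
Let $1\le E\le B$.
\begin{enumerate}[(i)]
\item There are $O(B^{5/2+\varepsilon})$ degenerate zeros.
\item There are $O(B^{3+\varepsilon}/E)$ nondegenerate zeros such that $d\mid w$ and $d^2\mid x_1$ for some $d\ge E$.
\item For every set $\mathcal Z$ of $O(B^3/E)$ triples,
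\[
\sum_{z\in\mathcal Z}\bigl(A(z)+N^*(z)\bigr)\ll B^{3+\varepsilon}E^{-1/4}.
\]
\end{enumerate}
The same statements hold after permuting the indices.
\end{prop}

\begin{proof}
(i) If $n_1=0$, then $\xi=0$ by \eqref{eq:norm}, so $y_3=0$. If $y_3=0\neq y_1y_2$, then $n_1n_2=c^2y_1^2y_2^2$, and the divisor bound gives $O(B^{2+\varepsilon})$ zeros. If $y_2=y_3=0$, then $n_1=0$, with the same result. There are $O(B^{1+\varepsilon})$ values of $z$ with $\Delta=0\ne n$. For each of them, $4cx_2nx_1=(2cx_2y_2-by_1y_3)^2$ leaves $O(B^{1/2})$ values of $x_1$ and then $O(B)$ values of $w$.

(ii) By \eqref{eq:disc}, $g(z)$ divides $\delta y_1^2$. Hence $y_1$ and $\Delta'$ determine a triple up to $O(B^\varepsilon)$ choices. For a set of $O(TY)$ triples with $|y_1|\le Y$, where $T,Y\geq1$, it follows that
\begin{equation}\label{eq:sumDelta}
\sum_z|\Delta'|^{-1/2}\ll B^\varepsilon YT^{1/2}.
\end{equation}
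Call a zero \emph{$i$-reduced} if no $d>1$ satisfies $d\mid y_j$, $d\mid y_k$ and $d^2\mid x_i$. Above a given triple, a $1$-reduced zero is determined by the direction of $w$, up to the sign of $w$. By Lemma~\ref{lem:cover}, the number of these zeros with $|x_1|\le T$ is
\begin{equation}\label{eq:reduced}
\ll B^\varepsilon(1+T|\Delta'|^{-1/2}).
\end{equation}
By successive division, a zero as in (ii) can be written as $x_i=d_i^2x_i'$, $y_i=d_jd_ky_i'$, where $d_1\ge E$ and $\xx'$ is $i$-reduced for every $i$. Choose $i$ with $d_i$ minimal, and apply \eqref{eq:reduced} and \eqref{eq:sumDelta} with the index $i$. The number of $\xx'$ is
\[
\ll B^{3+\varepsilon}\bigl((d_jd_k)^{-3}+(d_1d_2d_3)^{-2}\bigr)\ll B^{3+\varepsilon}(d_1d_2d_3)^{-2}.
\]
Summation over $d_1,d_2,d_3$ gives (ii).

(iii) By \eqref{eq:sumDelta}, $\sum_{\mathcal Z}A(z)\ll B^{3+\varepsilon}E^{-1/2}$. Now use (ii) with $E^{1/4}$ in place of $E$. By \eqref{eq:reduced}, only $O(B^\varepsilon E^{1/4}A(z))$ zeros above $z$ remain.
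\end{proof}

Since $y_1$ and $n$ determine a triple up to $O(B^\varepsilon)$ choices, we also have
\begin{equation}\label{eq:sparse}
\#\{z:\gcd(n,y_1)>E\text{ or the powerful part of $n$ exceeds }E^2\}\ll B^{3+\varepsilon}/E .
\end{equation}

\section{Parameterization of integral points}\label{sec:param}

Fix integral ideals $\fc$ representing the ideal classes of $K$, and put $S=|2ac\delta Q|\prod_\fc\Nm\fc$. For a triple $z$, let $h(z)$ be the largest divisor of $n$ composed of primes dividing $Sx_3$, and let $n'=|n|/h(z)$. Given $w$, we define $\xx$ by setting $x_1=q(w)/n$. Let $\psi_z(w)$ be the indicator function of $\xx\in\xx_0+Q\ZZ^6$. For $e\mid n'$ and an integral ideal $\fa$ of norm $n'/e$, put $\psi_{z,e,\fa}(w)=\psi_z(w)\mathbf 1_{\xi\in e\fa}$.

\begin{lemma}\label{lem:decomp}
We have $\psi_z=\sum_{e\mid n'}\mu(e)\chi(e)\sum_{\Nm\fa=n'/e}\psi_{z,e,\fa}$.
\end{lemma}

\begin{proof}
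Assume that $\psi_z(w)=1$, so that $n'\mid\Nm\xi$ by \eqref{eq:norm}. The sum is a product over $p^j\,\|\,n'$. If $p$ is inert, the factor has exactly one term, and it equals $1$. If $p$ splits and $\xi$ has valuations $r,r'$, then $r+r'\geq j$. The terms with $e=p$ number $\min(r,j)-\max(0,j-r')$, and those with $e=1$ number one more.
\end{proof}

Fix positive integers $h,e\le Z$, one of the ideals $\fc$, and one of the two numbers $\kappa=\pm c^3he/\Nm\fc$. On $K^2$, define a Hermitian form and a $\QQ$-bilinear form $\beta$ with rational values by
\[
\langle(\alpha,\nu),(\alpha',\nu')\rangle=\alpha\bar\alpha'-\kappa\nu\bar\nu',\qquad
S^2\langle u,v\rangle\in\beta(u,v)+\QQ\theta .
\]
We fix a Euclidean norm on $K^2\otimes\RR$. Let $V=\QQ\times K\subset K^2$. The form $\beta$ is integral on $\OO^2$. Its determinant $D$ on $\ZZ\times\OO$ is nonzero, is $\lz1$, and involves only primes dividing $She$, as one sees in the basis $1,\theta$ of $K$. For $u\in V\otimes\RR$, we write $u^\perp=\{v\in V\otimes\RR:\beta(u,v)=0\}$.

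Let $m$ be an integer with $B/Z\le|m|\le B$ whose powerful part is at most $Z$. Let $m_0$ be its largest positive divisor coprime to $She$, so that $m_0\approx B$. A \emph{pair} $(m,\rho)$ consists of such an $m$ and a class $\rho\in\OO/m_0\OO$ with $\Nm\rho\equiv\kappa\pmod{m_0}$. There are $\lz B^2$ pairs. Each defines lattices
\[
\MM_\rho=\{(\alpha,\nu)\in\ZZ[\sqrt\delta]\times\OO:\alpha\equiv\rho\nu\bmod m_0\OO\},\qquad L_\rho=\MM_\rho\cap V
\]
of ranks $4$ and $3$ and of covolume $\asymp m_0^2$. The form $\beta/m_0$ is integral on $\MM_\rho$, and its determinant on $L_\rho$ is $Dm_0$. Its Gram determinant on the vectors $(1,\rho^{-1})$, $(m_0,0)$ is a unit modulo $m_0$. Hence the cokernel of its Gram matrix on $L_\rho$ is cyclic at all primes dividing $m_0$.

For $0\ne u\in L_\rho$, define $G(u)\geq1$ by $\beta(u,L_\rho)=G(u)m_0\ZZ$. If $|u|\approx B$, then
\begin{equation}\label{eq:covol}
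\operatorname{covol}(L_\rho\cap u^\perp)\approx B^2/G(u).
\end{equation}

Now let $z$ be a triple with $x_3=m$ and $h(z)=h$. Let $\fa$ have norm $n'/e$, and suppose that $\fa\fc=\nu\OO$. Then $c^3n=-\kappa\Nm\nu$ for one choice of the sign of $\kappa$. Put
\begin{equation}\label{eq:uv}
u=(\alpha,\nu)=(c^2y_1,\nu),\qquad v=(c^3hy_2,\nu'),\quad\text{where}\quad \kappa\nu\bar\nu'=c^3h\xi .
\end{equation}
By \eqref{eq:norm},
\begin{equation}\label{eq:inverse}
\langle u,u\rangle=ac^3mx_2,\qquad\langle u,v\rangle=c^3h\theta my_3,\qquad\langle v,v\rangle=ac^5h^2mx_1 .
\end{equation}
For fixed $u$, the map $w\mapsto v$ is a rational linear isomorphism from $\RR^2$ onto $u^\perp$.

\begin{lemma}\label{lem:param}
Suppose that all primes dividing $h$ divide $Sm$, and that $\gcd(e,Sm)=1$. There are an integer $k\lz1$ and functions $\psi_\rho:(L_\rho/kL_\rho)^2\to\{0,1\}$ with the following property. The formulas \eqref{eq:uv} and $\rho=\alpha/\nu$ identify the data $(z,\nu,w)$ as above with $\psi_{z,e,\fa}(w)=1$ with the data $(\rho,u,v)$ satisfying
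\[
u,v\in L_\rho,\qquad\beta(u,v)=0,\qquad\psi_\rho(u,v)=1,\qquad\gcd(\alpha,m_0)=1
\]
for which the corresponding $z$ is a triple. Moreover, for such $u$, every $v\in kL_\rho\cap u^\perp$ corresponds to a $w\in\ZZ^2$ with $n\mid q(w)$.
\end{lemma}

\begin{proof}
Since $\bar\nu'=\pm\xi\Nm\fc/(e\nu)$, the condition $\xi\in e\fa$ means $\nu'\in\fc$. As $n$ is coprime to $m_0$, so are $\nu$ and $\alpha$. The first equation in \eqref{eq:inverse} gives $\Nm\rho\equiv\kappa$, and then the second gives $v\in L_\rho$.

Conversely, let $u,v\in L_\rho$ with $\beta(u,v)=0$ and $\nu\ne0$. Then \eqref{eq:uv} and \eqref{eq:inverse} define a rational zero $\xx$ of $F$. Its coordinates are polynomials in the coordinates of $u,v\in L_\rho$, with denominators dividing a fixed power of $Sh|m|/m_0$. We must require that $\xx\in\xx_0+Q\ZZ^6$, that $\nu,\nu'\in\fc$, and that $\Nm\nu/\Nm\fc$ is coprime to $Sm/m_0$ and to $m_0$. The last condition is $\gcd(\alpha,m_0)=1$. The others are periodic modulo a fixed power $k$ of $Sh|m|/m_0$, which we choose large enough to clear all denominators.
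\end{proof}

A pair is called \emph{$Y$-regular} if $\lambda_1(L_\rho)\ge B^{2/3}/Y$ and $\lambda_1(\MM_\rho)\ge B^{1/2}/Y$.

\begin{lemma}\label{lem:regular}
For $Y\ge1$, the number of pairs that are not $Y$-regular is $\lz B^2/Y^2+B^{5/3}$.
\end{lemma}

\begin{proof}
Let $0\ne u\in\OO^2$ have content $f$. Given $m$, the conditions $u\in\MM_\rho$ and $\Nm\rho\equiv\kappa$ leave $\lz\gcd(f,m_0)$ values of $\rho$. Indeed, at an inert prime, $\rho$ is determined modulo $m_0/\gcd(f,m_0)$ and lies on a smooth conic. At a split prime, one of its two components is determined to this precision, and it determines the other.

If $\langle u,u\rangle\ne0$, then $m_0\mid S\langle u,u\rangle$ leaves $\lz1$ values of $m$. The contents of the vectors of length at most $T$ sum to $O(T^3)$ in $\ZZ\times\OO$ and to $O(T^4)$ in $\OO^2$. If $\langle u,u\rangle=0$, then $\alpha$ determines $u$ up to $\lz1$ choices, and the sum of $\gcd(f,m)$ over $m$ is $\lz B$. So we get $\lz T^3+TB$ pairs with $\lambda_1(L_\rho)\le T$ and $\lz T^4+T^2B$ pairs with $\lambda_1(\MM_\rho)\le T$.
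\end{proof}

For the rest of this section and in the next, we fix $Y\lz1$ and consider only $Y$-regular pairs. All minima of $L_\rho$ are then $\approx B^{2/3}$, and all minima of $\MM_\rho$ are $\approx B^{1/2}$. Fix a reduced basis of each $L_\rho$, and let $A_\rho$ be the Gram matrix of $\beta/m_0$ in this basis.

\begin{lemma}\label{lem:isometry}
Given $(m,\rho)$, there are $\lz1$ pairs $(m,\tilde\rho)$ such that $L_{\tilde\rho}=\phi L_\rho$ for some isometry $\phi$ of $(V,\beta)$ with $\|\phi\|\lz1$. In particular, every matrix equals $A_\rho$ for $\lz1$ pairs.
\end{lemma}

\begin{proof}
Extend $\phi$ to an isometry of the quadratic form $\langle u,u\rangle$ on $K^2$ by fixing $u_0=(\sqrt\delta,0)$, which is orthogonal to $V$. Let $L_\rho^\#$ be the projection of $\MM_\rho$ to $V$. Away from $m_0$, it equals $L_\rho$. At primes dividing $m_0$, the form $\langle u,u\rangle/m_0$ is unimodular on $\MM_\rho$, so $L_\rho^\#$ is the dual of $L_\rho$. Hence $\phi L^\#_\rho=L^\#_{\tilde\rho}$. We have
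\[
\MM_\rho=\{u+su_0:u\in L_\rho^\#,\ s\in\ZZ,\ s\equiv t_\rho(u)\bmod m_0\}
\]
for an isomorphism $t_\rho:L^\#_\rho/L_\rho\to\ZZ/m_0\ZZ$ with $\delta t_\rho(u)^2\equiv\langle u,u\rangle$. Thus $t_{\tilde\rho}\circ\phi$ is $t_\rho$ times a square root of $1$ modulo $m_0$. This leaves $\lz1$ possibilities for the lattice $\phi^{-1}\MM_{\tilde\rho}$, whose minima are $\approx B^{1/2}$. The map $\phi^{-1}\sqrt\delta\,\phi$ preserves this lattice and has norm $\lz1$, so there are $\lz1$ possibilities for it as well.

If $\phi_1,\phi_2$ give the same map, then $\phi_2\phi_1^{-1}$ is a $K$-linear isometry fixing $u_0$. So it has the form $(\alpha,\nu)\mapsto(\alpha,\zeta\nu)$. It preserves $L_{\tilde\rho_i}\cap(0\times K)=0\times m_0\OO$, so $\zeta$ is a unit of size $\lz1$, and $\tilde\rho_2=\tilde\rho_1/\zeta$. The last assertion follows because $\det A_\rho$ determines $m_0$, and $|m|/m_0\lz1$.
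\end{proof}

All Gram matrices of multiples of $\beta$ on $V$ are zeros of one cubic form
\[
\Psi(M)=\det(M+M^{\mathsf T})-c_0\det M,\qquad c_0\in\QQ .
\]

\begin{lemma}\label{lem:algebraic}
If $\iota\in\mathrm{GL}_3(\QQ)$ is not a scalar, then $\Psi(A_\rho\iota)=0$ for only $\lz B^{11/6}$ pairs, uniformly in $\iota$.
\end{lemma}

\begin{proof}
We have $A_\rho=U^{\mathsf T}JU$. Here $J$ is the Gram matrix of $\beta/m_0$ in a reduced basis of $\MM_\rho$, and has integer entries $\lz1$. The matrix $U\in\ZZ^{4\times3}$ has entries $\lz B^{1/6}$. By Lemma~\ref{lem:isometry}, it suffices to show for each $J$ that the polynomial $\Psi(U^{\mathsf T}JU\iota)$ in the twelve entries of $U$ is nonzero.

On $\QQ^2\subset K^2$, the form $\beta$ is symmetric and nondegenerate. So every complex symmetric matrix $M$ of rank two is of the form $U^{\mathsf T}JU$ with complex $U$. Let $r$ span its kernel, so that $\adj M$ is a nonzero multiple of $rr^{\mathsf T}$. For singular $3\times3$ matrices, $\det(N+N^{\mathsf T})=2\tr(\adj(N)N^{\mathsf T})$. Hence $\Psi(M\iota)$ is a nonzero multiple of $(\iota r)^{\mathsf T}M(\iota^{-1}r)$. Choose $r$ not to be an eigenvector of $\iota$. Then $\iota r$ and $\iota^{-1}r$ are nonzero in $\CC^3/\CC r$, and a general $M$ with kernel $\CC r$ gives a nonzero value.
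\end{proof}

\section{Counting on flag varieties}\label{sec:flag}

Put
\[
P=B^{1/200},\qquad R=(B/P)^{1/3}.
\]
We first prove two estimates for primitive $\bs,\bt\in\ZZ^3$ with $\bs\cdot\bt=0$, $|\bs|\approx R^2$ and $|\bt|\approx R$, subject to a linear congruence on $\bs$. The first is for small moduli and the second for large moduli.

\begin{lemma}\label{lem:small}
Let $\Phi$ be supported where both arguments have length $\approx1$, with size and Lipschitz constant $\lz1$. Assume that, for every $\bs$, the integral of $\Phi(\bs,\cdot)$ over the plane orthogonal to $\bs$ vanishes. Let $d\le R^3/P$, and let $\ell\in\ZZ^3$ be primitive modulo $d$. Assume that $\Lambda_d=\{\bs\in\ZZ^3:d\mid\ell\cdot\bs\}$ has $\lambda_3\le R^{11/10}$. Let $k\lz1$ be coprime to $d$. Then
\[
\sum_{\bs\in\Lambda_d}\ \sum_{\bs\cdot\bt=0}\Phi(\bs/R^2,\bt/R)\lz\frac{R^6}{dP^{1/4}},
\]
where $\bs,\bt$ run over primitive vectors of $\ZZ^3$ in fixed classes modulo $k$.
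\end{lemma}

\begin{proof}
Fix $\bt$. The lattice $\Gamma$ of integer vectors orthogonal to $\bt$ has covolume $|\bt|$, and $\Gamma/(\Gamma\cap\Lambda_d)$ is cyclic of order $d/e_\bt$, where $e_\bt=\gcd(d,\ell\wedge\bt)$. Let $\lambda_\bt=\lambda_1(\Gamma\cap\Lambda_d)$. We remove the primitivity of $\bs$ by M\"obius inversion. The first minimum $\lambda$ of $j\Gamma\cap\Lambda_d$ is at least $\max(j,j\lambda_\bt/\gcd(j,d))$. The error in the count for this lattice is $\lz\min(R^2/\lambda,R^4/\lambda^2)$. Summing over $j$, we find that the sum over $\bs$ is
\begin{equation}\label{eq:inner}
\frac{\gamma R^3I(\bt/R)}{\pi(d/e_\bt)},\quad\text{up to an error}\ \lz\frac{R^2}{\lambda_\bt}.
\end{equation}
Here $\pi(r)=\#\PP^1(\ZZ/r\ZZ)$, the number $\gamma\in[0,1]$ depends only on the classes modulo $k$, and $I(\bt)=|\bt|^{-1}\int_{\bs\cdot\bt=0}\Phi(\bs,\bt)\dd\bs$. By Fubini's theorem, $\int I=0$. Both the sum over $\bs$ and the main term in \eqref{eq:inner} are $\lz R^3e_\bt/d$.

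For $f\mid d$, the vectors with $f\mid\ell\wedge\bt$ form the lattice $\ZZ\ell+f\ZZ^3$ of index $f^2$. It contains $\lz R^3/f^2+R^2/f+1$ of our primitive vectors. Therefore
\begin{equation}\label{eq:etail}
\sum_\bt\sum_{f\mid e_\bt,\ f>P^{1/4}}f\lz R^3P^{-1/4}+R^2+d\lz R^3P^{-1/4}.
\end{equation}

Put $T_0=P^{1/4}d/R\le R^2$. The errors in \eqref{eq:inner} with $\lambda_\bt>T_0$ are acceptable. If $\lambda_\bt\le T_0$, a shortest vector is $f\bs_0$, where $f\mid d$ and $\bs_0\in\Lambda_{d/f}$ is primitive in $\ZZ^3$. For $T\ll T_0/f$, there are $\ll\min(T^3,f(T^3+TR^{11/5})/d)$ such $\bs_0$ with $|\bs_0|\asymp T$. Each is orthogonal to $\lz R^2/T$ vectors $\bt$. Using $\min(x,y)\le x^{1/3}y^{2/3}$, we see that the number of $\bt$ with $\lambda_\bt\le T_0$ is
\[
\lz R^2\bigl(T_0^2/d+(T_0R^{11/5}/d)^{2/3}\bigr)\lz R^3P^{-1/2}.
\]
Their errors are acceptable: use the bound $R^3e_\bt/d$, together with \eqref{eq:etail} when $e_\bt>P^{1/4}$.

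It remains to sum the main terms. Write $d/\pi(d/e_\bt)=\sum_{f\mid e_\bt}b_f$, where $b_f\lz f$. By \eqref{eq:etail}, we may restrict to $f\le P^{1/4}$. We remove the primitivity of $\bt$ by a sum over $j\mid\bt$. The terms $j>P$ contribute $\lz R^3/P^2$ to the sum of $I(\bt/R)$. For $j\le P$, the conditions on $\bt$ are periodic modulo $kfj$. Since $\int I=0$, the sum is then $\lz fjR^2$. The total is $\lz(R^3/d)(R^3P^{-7/4}+R^2P^{5/2})$, which is acceptable.
\end{proof}

Let $c_d$ denote the Ramanujan sum.

\begin{lemma}\label{lem:large}
Let $r(\bs)\lz1$ be supported on primitive vectors with $|\bs|\approx R^2$. If $m_1\approx B$, $d\mid m_1$ and $d>R^3/P$, then
\[
\sum_{\ell\in\PP^2(\ZZ/m_1\ZZ)}\Bigl|\frac1{m_1}\sum_\bs r(\bs)c_d(\ell\cdot\bs)\Bigr|^2\lz\frac{B^3}{P^2}.
\]
\end{lemma}

\begin{proof}
Each $\ell$ has $\varphi(m_1)$ representatives, which give the same inner sum. Extend the sum to all of $(\ZZ/m_1\ZZ)^3$ and open the square. By orthogonality, the left side is $\lz d$ times the number of $(\bs,\bs')$ with $d\mid\bs\wedge\bs'$. There are $\lz R^6$ of these with $\bs'=\pm\bs$. Otherwise $\bs\wedge\bs'=d\bt$ with $0<|\bt|\lz R^4/d$. Given $\bt$, there are $\lz R^4\gcd(\bt)/|\bt|$ choices of $\bs$. Then $\bs'$ is determined modulo $\ZZ\bs$, which leaves $\lz1$ choices. So the left side is $\lz dR^6+R^{12}/d\lz B^3/P^2$.
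\end{proof}

We return to the lattices $L_\rho$.

\begin{prop}\label{prop:amplified}
Let $k,g,Y\lz1$. For each $Y$-regular pair, let $\psi$ be a function on $(L_\rho/kL_\rho)^2$ with $|\psi|\le1$. Let $\Phi$, which may also depend on the pair, be a function on $(V\otimes\RR)^2$ supported where $|u|,|v|\approx B$, whose derivatives of order $j\le7$ are $\lz B^{-j}$. Assume that $\int_{u^\perp}\Phi(u,v)\dd v=0$ for all $u$. Put
\[
\Sigma(m,\rho)=\sum_{\substack{u\in L_\rho\\G(u)=g}}\ \sum_{\substack{v\in L_\rho\cap u^\perp\\v\text{ primitive}}}\Phi(u,v)\psi(u,v).
\]
Then $\sum_{(m,\rho)}|\Sigma(m,\rho)|\ll B^3Z^{-C_0}$ for any given $C_0$, if $\eta$ is small enough.
\end{prop}

\begin{proof}
By \eqref{eq:covol}, the inner sum is always $\lz1$.

\emph{Step 1: cutting into pieces.} Let $p\in(P,2P]$ be a prime not dividing $m$. There are $\gg P/\log P$ such primes, and they do not divide $Shekg$. Write $L=L_\rho$. For $x\in\PP(L/pL)$, put
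\[
L_x=pL+\ZZ x,\qquad L_x'=\{v\in L:p\mid\beta(x,v)\}.
\]
These lattices have indices $p^2$ and $p$. The form $\beta/(pm_0)$ is integral on $L_x\times L_x'$, and its determinant is $\pm Dm_0$, \emph{independently of $p$}. Every $u$ with $G(u)=g$ lies in exactly one $L_x$. For $u\in L_x\setminus pL$, we have $L\cap u^\perp=L'_x\cap u^\perp$ and $\beta(u,L_x')=G(u)pm_0\ZZ$. Each $L_x$ contains $\lz B/P^2$ vectors of length $\lz B$, and $pL$ contains $\lz B/P^3$.

Let $1\le T\le P^{1/4}$. We discard the $p+1$ points $x$ with $p\mid\beta(x,x)$, and those with $\lambda_1(L_x')<B^{2/3}P^{1/3}/T$. There are $\lz P/T^3$ nonzero vectors of $L$ that are this short. None lies in $pL$, so each lies in $p+1$ of the lattices $L_x'$. Hence the discarded points contribute $\lz B/T^3$ to $\Sigma(m,\rho)$. We fix $T$ as a power of $Z$ that makes this acceptable.

Call the remaining quadruples $j=(m,\rho,p,x)$ \emph{pieces}. Let $\Sigma_j$ be the sum of $\Phi\psi$ over all $u\in L_x$ with $\beta(u,L_x')=gpm_0\ZZ$ and all primitive $v\in L_x'\cap u^\perp$. The terms with $u\in pL$ contribute $\lz B/P^3$ to $\Sigma_j$. After averaging over $p$, it suffices to prove that
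\begin{equation}\label{eq:goal}
\sum_j|\Sigma_j|\lz B^3P^{3/4}.
\end{equation}

\emph{Step 2: common coordinates.} For each piece, choose a reduced basis $e_1,e_2,e_3$ of $L_x'$. Its vectors have lengths $\approx B^{2/3}P^{1/3}$. The map $u\mapsto(\beta(u,e_i)/(pm_0))_i$ identifies $L_x$ with a lattice $\Lambda(j)\subset\ZZ^3$ of index $|D|m_0$. Since $pL\subset L_x$, we have $\lambda_3(\Lambda(j))\lz RP^{2/3}$. Write the image of $u$ as $g\bs$, and let $\bt$ be the coordinate vector of $v$. Then $\bs,\bt$ are primitive and orthogonal. The weight becomes $\Phi_j(\bs/R^2,\bt/R)$, where $\Phi_j$ satisfies the hypotheses of Lemma~\ref{lem:small} and has derivatives $\lz1$ up to order $7$.

Let $m_1\approx B$ be the largest divisor of $m_0$ coprime to $kg$, and put $k'=kg|D|m_0/m_1$. The group $\ZZ^3/\Lambda(j)$ is cyclic at the primes dividing $m_1$. So the condition $g\bs\in\Lambda(j)$ consists of a congruence $m_1\mid\ell_j\cdot\bs$, with $\ell_j\in\PP^2(\ZZ/m_1\ZZ)$, and a condition modulo $k'$. The value of $\psi$ also depends only on $(\bs,\bt)$ modulo $k'$. Given $m$, the point $\ell_j$ determines $\Lambda(j)$ up to $\lz1$ choices.

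\emph{Step 3: coincidences.} Let $\mathcal N_m$ be the number of $(j,\tilde\jmath)$ with first entry $m$ and $\Lambda(j)=\Lambda(\tilde\jmath)$. We claim that
\begin{equation}\label{eq:coincidences}
\sum_m\mathcal N_m\lz B^2P^3.
\end{equation}
We mark the data of $\tilde\jmath$ with a tilde. A coincidence yields $\phi,\phi'\in\mathrm{GL}(V)$ of norm $\lz1$ with
\[
\phi L_x=\tilde L_{\tilde x},\qquad\phi'L'_x=\tilde L'_{\tilde x},\qquad\beta(\phi u,\phi'v)=(\tilde p/p)\beta(u,v).
\]
In the reduced bases of $L$ and $\tilde L$, their matrices $\gamma,\gamma'$ have entries in $p^{-1}\ZZ$ of size $\lz1$, and $\gamma^{\mathsf T}A_{\tilde\rho}\gamma'=(\tilde p/p)A_\rho$.

Suppose that $\iota=\gamma'\gamma^{-1}$ is not a scalar. There are $\lz P^{20}$ choices of $p,\tilde p,\gamma,\gamma'$. From $\Psi(A_\rho)=0$ we get $\Psi(A_{\tilde\rho}\iota)=0$. So Lemma~\ref{lem:algebraic} leaves $\lz B^{11/6}$ pairs $(m,\tilde\rho)$. Then $A_\rho$ is determined, and Lemma~\ref{lem:isometry} leaves $\lz1$ values of $\rho$. With $O(P^4)$ choices of $x,\tilde x$, the total is $\lz P^{24}B^{11/6}\le B^2$.

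Suppose that $\phi'=\lambda\phi$ with $\lambda\in\QQ$. Comparing indices gives $\det\phi=\pm(\tilde p/p)^2$ and $\det\phi'=\pm\tilde p/p$. Hence $\lambda^3=\pm p/\tilde p$, so $p=\tilde p$ and $\lambda=\pm1$. Now $\beta(\phi u,\phi v)=\lambda\beta(u,v)$, and taking determinants gives $\lambda=1$. Since $p\nmid\beta(x,x)$, we have $L=L_x+L'_x$, and likewise for $\tilde L$. So $\phi$ is an isometry with $\phi L=\tilde L$. Given $j$, Lemma~\ref{lem:isometry} leaves $\lz1$ values of $\tilde\rho$. The matrix $\gamma$ is integral, so there are $\lz1$ choices for it, and it determines $\tilde x$. As there are $\lz B^2P^3$ pieces, \eqref{eq:coincidences} follows.

\emph{Step 4: conclusion.} Split $(\bs,\bt)$ into classes modulo $k'$ and insert
\[
\mathbf 1_{m_1\mid\ell_j\cdot\bs}=\frac1{m_1}\sum_{d\mid m_1}c_d(\ell_j\cdot\bs).
\]
For $d\le R^3/P$, write $c_d(r)=\sum_{f\mid\gcd(d,r)}f\mu(d/f)$ and apply Lemma~\ref{lem:small} with the modulus $f$. This is permitted because $\Lambda_f\supset\Lambda(j)$. These $d$ contribute $\lz R^6/(BP^{1/4})=BP^{-9/4}$ to each piece, and $\lz B^3P^{3/4}$ in total.

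For $d>R^3/P$, expand $\Phi_j$ in a Fourier series on a cube of side $\lz1$ that is independent of $j$. The coefficient at $\tau\in\ZZ^6$ is $\lz(1+|\tau|)^{-7}$. We keep $\bs,\bt$ restricted to ranges $|\bs|\approx R^2$, $|\bt|\lz R$ independent of $j$. For each $m$, each $\tau$ and each class modulo $k'$, the sum over $\bt$ is then a function $r(\bs)\lz1$ that does not depend on the piece. By the Cauchy--Schwarz inequality, Lemma~\ref{lem:large} and \eqref{eq:coincidences}, these $d$ contribute
\[
\lz\sum_m\mathcal N_m^{1/2}\frac{B^{3/2}}P\lz(B\cdot B^2P^3)^{1/2}\frac{B^{3/2}}P=B^3P^{1/2}.
\]
This proves \eqref{eq:goal}.
\end{proof}

\section{The asymptotic formula}\label{sec:asymptotic}

Choose a smooth function $0\le W\le\mathbf 1_\BB$ whose derivatives of order $j$ are $O_j(Z^j)$, with the following two properties. It vanishes if one of $|x_i|,|y_i|,|n_i|,|\Delta_i|$ is at most $1/Z$. It equals $1$ at those points of $\BB$ where all these numbers, and the distance to the boundary of $\BB$, exceed $2/Z$.

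For a triple $z$ and a periodic function $\psi$ on $\ZZ^2$ with mean value $\overline\psi$, put
\[
N_z(\psi)=\sum_{w\in\ZZ^2}\psi(w)W(\xx/B),\qquad M_z(\psi)=\overline\psi\int_{\RR^2}W(\xx/B)\dd w ,
\]
where again $x_1=q(w)/n$. We have $N_z(\psi_z)\le N^*(z)$, and $M_z(\psi_z)\ll B^\varepsilon A(z)$ by Lemma~\ref{lem:cover}.

\begin{prop}\label{prop:comparison}
If $\eta$ is small enough, then
\[
\sum_z\bigl(N_z(\psi_z)-M_z(\psi_z)\bigr)\ll B^{3+\varepsilon}Z^{-1/16}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: truncation.} We insert Lemma~\ref{lem:decomp}. Each $z$ has $O(B^\varepsilon)$ terms, and $0\le\psi_{z,e,\fa}\le\psi_z$. We discard all $z$ for which $h(z)>Z$, or $\gcd(n,y_1)>Z^{1/2}$, or the powerful part of $x_3$ exceeds $Z$. Every prime dividing $h(z)$ divides $Sy_1$. So \eqref{eq:sparse} shows that there are $O(B^{3+\varepsilon}Z^{-1/4})$ such triples, and their contribution is acceptable by Proposition~\ref{prop:upper}(iii).

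Consider a remaining term with squarefree $e>Z$. Then $e'=e/\gcd(e,y_1)>Z^{1/2}$. If $\psi_{z,e,\fa}(w)=1$, then $\xi\in e\OO$ gives $e'\mid y_2$. Also $en'\mid\Nm\xi$, so \eqref{eq:norm} gives $e'n\mid q(w)$. Thus $\gcd(x_1,y_2)>Z^{1/2}$, and these zeros are acceptable by Proposition~\ref{prop:upper}(iii) with the index $2$. By \eqref{eq:disc}, $e'$ is coprime to $\Delta$. The proof of Lemma~\ref{lem:cover}, with the modulus $e'n$, therefore gives $M_z(\psi_{z,e,\fa})\ll B^\varepsilon A(z)/e'$. This is acceptable too.

\emph{Step 2: passage to $L_\rho$.} We may now fix $h,e\le Z$, $\fc$ and $\kappa$ as in Section~\ref{sec:param}, and it suffices to bound their contribution by $O(B^3Z^{-3})$. We replace the sum over $\fa$ by a sum over generators $\nu$ of $\fa\fc$, with a weight $\omega(\nu)\ge0$ whose sum over each orbit of the unit group is $1$. For imaginary $K$, we take $\omega$ constant. For real $K$, we take a smooth compactly supported function of $\log|\nu/\bar\nu|$. In both cases, the two conjugates of $\nu$ have size $\approx B$, and $|v|\approx|w|$ in \eqref{eq:uv}.

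We apply Lemma~\ref{lem:param}. The weight $\omega(\nu)W(\xx/B)$ is the restriction to $\beta(u,v)=0$ of a function $\Phi_0(u,v)$ with the support and derivative bounds of Proposition~\ref{prop:amplified}. To see this, define $y_3$ through the $\theta$-coordinate of $\langle u,v\rangle$ in \eqref{eq:inverse}, and multiply by a bump function of $\beta(u,v)/B^2$. We must bound
\begin{equation}\label{eq:discrepancy}
\sum_{(m,\rho)}\ \sum_{\substack{u\in L_\rho\\\gcd(\alpha,m_0)=1}}r_0(u).
\end{equation}
Here $m$ is as in Lemma~\ref{lem:param}, and $r_0(u)$ is the sum of $\Phi_0\psi_\rho$ over $v\in\Gamma_u=L_\rho\cap u^\perp$, minus its expected value. The expected value is the mean of $\psi_\rho(u,\cdot)$ on $\Gamma_u$, times $\int_{u^\perp}\Phi_0$, divided by the covolume of $\Gamma_u$. Only those $u$ that come from a triple $z$ contribute, and each $z$ arises $\lz1$ times.

\emph{Step 3: a bounded model.} Let $E$ be a large power of $Z$, to be fixed below. Put
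\begin{gather*}
\Phi(u,v)=\Phi_0(u,v)-E^{-4}\Phi_0(u,v/E^2),\\
r(u)=\mathbf 1_{G(u)\le E^3}\sum_{s\le E^4}\ \sum_{v\in\Gamma_u\text{ primitive}}\Phi(u,sv)\psi_\rho(u,sv).
\end{gather*}
The integral of $\Phi(u,\cdot)$ over $u^\perp$ is zero. We claim that $r_0$ can be replaced by $r$ in \eqref{eq:discrepancy}, with an error $\lz B^3E^{-1/4}$.

Suppose first that $\lambda_1(\Gamma_u)\ge B/E$. Then $G(u)\lz E^2$ by \eqref{eq:covol}, and only $s\lz E^3$ contribute. So $r(u)$ is the sum of $\Phi\psi_\rho$ over all of $\Gamma_u$. The dilated term reproduces the expected value up to an error $\lz E^{-4}(1+E^2B/\lambda_1)\lz1/E$. Hence $r(u)-r_0(u)\lz1/E$.

Suppose next that $\lambda_1(\Gamma_u)<B/E$. By Lemma~\ref{lem:param}, there is a nonzero $w\lz B/E$ with $n\mid q(w)$. If $q(w)=0$, then $\Delta$ is a square, which happens for $O(B^{2+\varepsilon})$ triples. Otherwise, as $|n|\ge B^2/Z$, a multiple $dw$ with $d\approx E$ gives a zero in $[-B,B]^6$ with $d^2\mid x_1\ne0$. By Proposition~\ref{prop:upper}(i) and (ii), $z$ lies in a set of $\lz B^3/E$ triples. Lemmas~\ref{lem:cover} and~\ref{lem:param}, with \eqref{eq:covol}, give $G(u)\lz g(z)\ll A(z)$. Thus the expected value is $\lz A(z)$, and the dilated part of $r(u)$ is $\lz E^{-4}(E^4G(u)+E^4)\lz A(z)$. The undilated parts of $r_0(u)$ and $r(u)$ are at most $N^*(z)$. The claim now follows from Proposition~\ref{prop:upper}(iii). We fix $E$ so that this error is acceptable. From now on, $r(u)\lz1$ for all $u\in L_\rho$.

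\emph{Step 4: conclusion.} We remove the coprimality condition by a sum of $\mu(t)$ over $t\mid\gcd(\alpha,m_0)$. The vectors of $L_\rho$ with $t\mid\alpha$ form a sublattice of index $t$ that contains $m_0(\ZZ\times\OO)$. So $\lz B/t$ of them have length $\lz B$. By this and Lemma~\ref{lem:regular}, the terms with $t>Y$ and the pairs that are not $Y$-regular contribute $\lz B^3/Y+B^{8/3}$. We fix $Y$ as a power of $Z$ that makes this acceptable. There remain $\lz1$ choices of $s$, $t$, $k$ and $G(u)$. For each of them, Proposition~\ref{prop:amplified} applies with the modulus $kt$.
\end{proof}

\section{The expected asymptotic formula}\label{sec:expected}

We have $M_z(\psi_z)=J(z/B)\prod_pR_p(z)$, where
\[
J(z)=\frac1{|n|}\int_{\RR^2}W(\xx)\dd w,\qquad R_p(z)=\frac1{|n|_p}\vol\{w\in\ZZ_p^2:\xx\in\BB_p\}.
\]
Write $\epsilon_v=(n,\delta)_v$. Then $\sigma_p^+=\int_{\ZZ_p^3}R_p$ and $\sigma_p^-=\int_{\ZZ_p^3}\epsilon_pR_p$.

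\begin{prop}\label{prop:expected}
The products $\prod_p\sigma_p^\pm$ converge, and $\sigma_p^\pm=1+\chi(p)/p+O(p^{-2})$. If $\eta$ is small enough, then
\[
\sum_zM_z(\psi_z)=B^3\Bigl(\int J\cdot\prod_p\sigma_p^++\int\epsilon_\infty J\cdot\prod_p\sigma_p^-\Bigr)+O(B^3/Z).
\]
\end{prop}

\begin{proof}
Let $j=v_p(n)$ and $T_p(z)=\sum_{i=0}^j\chi(p)^i$. Put $E_p=R_p$ for $p\mid S$, and $E_p=R_p-T_p$ for $p\nmid S$. In the second case, $E_p=0$ if $j=0$, and $\epsilon_pT_p=T_p$ always. If $p\mid n$ and $p\nmid Sy_1$, then $(\frac\Delta p)=\chi(p)$ by \eqref{eq:disc}. The evaluation of binary Gauss sums gives $R_p=1+(1-1/p)\sum_{i=1}^j\chi(p)^i$, so that $|E_p|\le j/p$. In all cases, the proof of Lemma~\ref{lem:cover} gives $R_p\le(2j+1)p^i$ with $i=\min(j,\lfloor v_p(\Delta)/2\rfloor)$.

Given $y_1$, $j$ and $i$, the product $x_2x_3$ lies in $O(1)$ classes modulo $p^{\max(j,2i)}$. This restricts $(x_2,x_3)$ to a set of measure $O((j+1)p^{-\max(j,2i)})$. For $p\nmid S$, we gain a further factor $1/p$, either from $p\mid y_1$ or from $|E_p|\le j/p$. Hence
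\begin{equation}\label{eq:local}
\int_{v_p(n)=j}|E_p|\ll(j+1)^3p^{-1-\lceil j/2\rceil}.
\end{equation}

Expanding the product over $p$, we obtain
\[
\prod_pR_p(z)=\sum_{h\ge1}E_h^*(z)\,(1*\chi)(|n|/h).
\]
Here $E^*_h=\prod_{p\mid hS}E_p$ if $h\mid n$ and $\gcd(n/h,hS)=1$, and $E_h^*=0$ otherwise. We have $E_h^*(z)\ll B^\varepsilon A(z)/h_1$, where $h_1$ is the product of the primes dividing $h$ but not $Sy_1$. If $h>Y$, then either $h_1>Y^{1/4}$, or $z$ lies in the set \eqref{eq:sparse} with $E\gg Y^{1/4}$. By Proposition~\ref{prop:upper}(iii), the terms with $h>Y$ contribute $\lz B^3Y^{-1/16}$. We fix $Y$ as a large power of $Z$.

Choose a smooth function $f$ on $(0,\infty)$ with $f(t)+f(1/t)=1$ and $f(t)=0$ for $t\ge2$. For $n'=|n|/h$ coprime to $hS$, the hyperbola method and Hilbert reciprocity give
\[
(1*\chi)(n')=(1+\chi(n'))\sum_{d\mid n'}\chi(d)f(d/\sqrt{n'}),\qquad\chi(n')=\epsilon_\infty\prod_{p\mid hS}\epsilon_p .
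\]
The functions $E_h^*$ and $E_h^*\prod_{p\mid hS}\epsilon_p$ are $\lz1$ and periodic modulo $(hS)^4$. Call their mean values $e_h^+$ and $e_h^-$.

For each $d\ll B$ coprime to $hS$, we apply Poisson summation in $z$. The ternary form $n$ is nondegenerate modulo $d$. So the Gauss sum of $(tn(z)+\tau\cdot z)/d$ vanishes unless $\gcd(t,d)\mid\tau$, and it has modulus at most $(d\gcd(t,d))^{3/2}$. Averaging over $t$ modulo $d$, we get
\[
\Bigl|\sum_{z\bmod d,\ d\mid n(z)}e^{2\pi i\tau\cdot z/d}\Bigr|\le(d\gcd(\tau,d))^{3/2}.
\]
The nonzero frequencies are negligible unless they are $\lz1$ and $d\approx B$. So they contribute $\lz B^{5/2}$ in total. The zero frequency gives
\[
B^3\sum_{h\le Y}\int J(z)(e_h^++\epsilon_\infty e_h^-)\sum_{\gcd(d,hS)=1}\chi(d)\varrho(d)f\Bigl(\frac{d\sqrt h}{B\sqrt{|n(z)|}}\Bigr)\dd z,
\]
where $\varrho(d)$ is the density of the condition $d\mid n(z)$.

For $p\nmid S$, we have $\varrho(p)=1/p$, and the bound for Gauss sums gives $\varrho(p^j)\ll p^{-j}$. So $\chi(d)\varrho(d)\mathbf 1_{\gcd(d,hS)=1}$ is the convolution of $\chi(d)/d$ with a function $b_d$ satisfying $\sum|b_d|d^{1/3}\ll h^\varepsilon$. By partial summation, the sum over $d$ equals $\prod_{p\nmid hS}t_p$ up to an error $\lz B^{-1/3}$, where
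\[
t_p=\sum_{j\ge0}\chi(p)^j\varrho(p^j)=\int_{\ZZ_p^3}T_p=1+\frac{\chi(p)}p+O(p^{-2}).
\]
By \eqref{eq:local}, $\sum_h|e_h^\pm|h^{1/4}$ converges, so we may complete the sum over $h$. For $p\nmid S$, we have $\sigma_p^+=t_p+\int E_p$ and $\sigma_p^-=t_p+\int\epsilon_pE_p$, and both integrals are $O(p^{-2})$. Therefore
\[
\sum_he_h^\pm\prod_{p\nmid hS}t_p=\prod_p\sigma_p^\pm .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:affine}]
Propositions~\ref{prop:comparison} and~\ref{prop:expected} give an asymptotic formula for the count weighted by $W$. Consider a nondegenerate zero in $B\BB$ with $W(\xx/B)\ne1$. For some $i$, its triple $z_i$ lies in a fixed set of size $O(B^{3+\varepsilon}/Z)$. By Proposition~\ref{prop:upper}, removing the weight costs $O(B^{3+\varepsilon}Z^{-1/4})$.

Similarly, consider the real points of $[-1,1]^6$ above $z_i$. The fibre has Leray measure $O(|\Delta_i|^{-1/2}\log(2+1/|n_i|))$, and this function lies in $L^{3/2}([-1,1]^3)$. So $\sigma_\infty^+$ is finite. By H\"older's inequality, $\int J$ and $\int\epsilon_\infty J$ differ from $\sigma_\infty^+$ and $\sigma_\infty^-$ by $O(Z^{-1/4})$. This proves the formula in Theorem~\ref{thm:affine} with $\eta_1=\eta/17$.

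Now take $\BB=[-1,1]^6$ and $Q=1$. M\"obius inversion gives Theorem~\ref{thm:main} with $\eta_0=\eta_1/3$ and the stated constant. All $\sigma_v^+$ are positive, so $\sigma^+>0$, and $|\sigma_v^-|\le\sigma_v^+$. If $\sigma^++\sigma^-$ were zero, each $\epsilon_v$ would be constant on the zeros in $\BB_v$ with $n_1\neq0$, and the product of these constants would be $-1$. But $\epsilon_v$ is invariant under scaling, and there are rational zeros with $n_1\ne0$. At such a zero the product is $1$. Hence $c_X>0$.
\end{proof}

\begin{remark}\label{rem:brauer}
By \eqref{eq:norm}, the quaternion algebras $(n_i,\delta)$ agree on $X$. They define a Brauer class on its smooth locus. Since $\sigma_p^+-\sigma_p^-\ll p^{-2}$, almost every adelic zero has only finitely many nontrivial symbols. So $\sigma^++\sigma^-$ is twice the measure of the set where $\prod_v(n_1,\delta)_v=1$. Densities of this kind appear for homogeneous spaces in \cite{BR}.

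To see that $\sigma^-$ matters, let $\xx_0$ be an integral zero with $n_1\ne0$. Let $\BB$ be a small box around a nonzero real multiple of $\xx_0$, and let $Q=r!$ with $r$ large. Then $\sigma^-/\sigma^+\to1$ as $r\to\infty$. The number of zeros is then nearly twice the Hardy--Littlewood prediction.
\end{remark}

\begin{thebibliography}{BMW26}

\bibitem[BBS14]{BBS} V.~Blomer, J.~Br\"udern and P.~Salberger, \emph{On a certain senary cubic form}, Proc. London Math. Soc. 108 (2014), 911--964.

\bibitem[BM90]{BM} V.~V. Batyrev and Yu.~I. Manin, \emph{Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. 286 (1990), 27--43.

\bibitem[BMW26]{BMW} T.~Browning, R.~Munshi and V.~Y. Wang, \emph{Beyond the square-root barrier: cubic forms of Perazzo type}, arXiv:2604.19045.

\bibitem[BR95]{BR} M.~Borovoi and Z.~Rudnick, \emph{Hardy--Littlewood varieties and semisimple groups}, Invent. Math. 119 (1995), 37--66.

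\bibitem[BT98]{BT} V.~V. Batyrev and Yu.~Tschinkel, \emph{Tamagawa numbers of polarized algebraic varieties}, Ast\'erisque 251 (1998), 299--340.

\bibitem[Bur62]{Burgess} D.~A. Burgess, \emph{On character sums and primitive roots}, Proc. London Math. Soc. 12 (1962), 179--192.

\bibitem[Der25]{Der} U.~Derenthal, \emph{Manin's conjecture for the chordal cubic fourfold}, arXiv preprint, April 2025.

\bibitem[FMT89]{FMT} J.~Franke, Yu.~I. Manin and Yu.~Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. 95 (1989), 421--435.

\bibitem[HB97]{HB} D.~R. Heath-Brown, \emph{The density of rational points on cubic surfaces}, Acta Arith. 79 (1997), 17--30.

\bibitem[IS95]{IS} H.~Iwaniec and P.~Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995), 301--320.

\bibitem[Pey95]{Peyre} E.~Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. 79 (1995), 101--218.

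\bibitem[Rog55]{Rogers} C.~A. Rogers, \emph{Mean values over the space of lattices}, Acta Math. 94 (1955), 249--287.

\bibitem[Sch95]{Schmidt} W.~M. Schmidt, \emph{Northcott's theorem on heights II. The quadratic case}, Acta Arith. 70 (1995), 343--375.

\bibitem[Wan21]{Wang} V.~Y. Wang, \emph{Sums of cubes and the Ratios Conjectures}, arXiv:2108.03398.

\end{thebibliography}

\end{document}
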